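\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\im}{im}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}

\title{Triviality of algebraic vector bundles is undecidable}
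\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
There is a smooth quasi-projective fivefold over $\QQ$ on which no algorithm decides whether a vector bundle of rank two is trivial. There is a smooth quasi-projective threefold on which no algorithm decides whether two vector bundles are isomorphic, whether an extension splits, or whether a bundle has a nonzero section. The same method shows that the existence of an additive group action on a smooth variety is undecidable, and that a triangular derivation of a polynomial ring can have undecidable image.
\end{abstract}

\maketitle

\section{Introduction}\label{sec intro}

Let $X$ be a smooth quasi-projective variety over $\QQ$, and suppose that vector bundles on $X$ are given to us by transition matrices. One would like to decide whether a given bundle is trivial, whether two bundles are isomorphic, whether a short exact sequence splits, and whether a bundle has a nonzero section. We show here that none of these problems has an algorithmic solution, even if $X$ is fixed and has small dimension.

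When $X$ is projective all four problems are decidable. The space of homomorphisms between two bundles is finite-dimensional and can be computed (see for example \cite{Smith}), and what remains is linear algebra. When $X$ is affine every short exact sequence of bundles splits and every nonzero bundle has a nonzero section. On affine space there is even an algorithm which trivialises any bundle \cite{LS}. On an arbitrary quasi-projective variety one can still compute kernels and cokernels, and a positive answer to any of the four questions can be confirmed by a search. The difficulty is that the sections of a bundle need not form a finitely generated module over $H^0(X,\cO_X)$, so that there is no evident point at which the search can be abandoned.

The same difficulty occurs for actions of the additive group $\GG_a$. A derivation of $\QQ[z_1,\dots,z_N]$ is \emph{triangular} if it sends each $z_i$ to a polynomial in $z_1,\dots,z_{i-1}$; it then generates an action of $\GG_a$ on affine space. Van den Essen's algorithm decides whether a polynomial lies in the image of such a derivation, provided that the kernel is finitely generated (see \cite[\S1.4]{vdE} and \cite[Chapter 8]{Fr}). The kernel need not be finitely generated \cite{Roberts}, and this leaves the general image membership problem open. It too has no algorithmic solution.

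Our results are collected in the following theorem. In it $\kk$ is any field of characteristic $0$. All the objects are defined over $\QQ$, and their properties are understood after extension of scalars to $\kk$.

\begin{thm}\label{main}
Let $S\subseteq\NN$ be a recursively enumerable set.
\begin{enumerate}[label=\emph{\roman*})]
\item There are a smooth quasi-projective threefold $X$, a vector bundle $\cF$ on $X$ and a computable sequence of extensions
\[ 0\to\cF\to\cE_n\to\cO_X\to0 \]
such that each of the following is equivalent to $n\in S$: the extension splits; $H^0(X,\cE_n)\neq0$; and $\cE_n\cong\cF\oplus\cO_X$.
\item There are a smooth quasi-projective fivefold $Z$, an open cover $Z=Z_0\cup Z_1$, regular functions $h$ and $y$ on $Z_0\cap Z_1$, and a computable sequence $\nu_n\in\NN$, such that the rank two bundle $\cV_n$ with transition matrix
\[ \begin{pmatrix}1&h\,y^{\nu_n}\\0&1\end{pmatrix} \]
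is trivial if $n\in S$ and is not globally generated if $n\notin S$.
\item There is a computable sequence of smooth quasi-projective varieties $W_n$, all of the same dimension, such that $W_n$ admits a non-trivial action of $\GG_a$ if and only if $n\in S$.
\item There are a triangular derivation $D$ of a polynomial ring and a computable sequence of polynomials $\Gamma_n$ such that $\Gamma_n\in\im D$ if and only if $n\in S$.
\end{enumerate}
\end{thm}

Taking $S$ to be the halting set, we see that all these properties are undecidable. By ii) this includes triviality, stable triviality and global generation of bundles of rank two. The threefold $X$ does not depend on $S$; it is the total space of a sum of two line bundles of degree zero on a curve.

We are not aware of an earlier answer to any of these problems. The closest results known to us are the following. Poonen proved that it is undecidable whether a variety has an automorphism taking a given point into a given subvariety \cite{P1}, and his survey \cite{P2} discusses other decision problems in algebraic geometry. For linear partial differential equations of arbitrary order, the existence of power series solutions \cite{DL} and of polynomial solutions \cite{AP} is undecidable. Those proofs substitute Euler operators into a Diophantine equation, so the order of the differential equation is the degree of the Diophantine one. In iv) there is a single equation $Dw=\Gamma_n$ of first order, with one unknown and with $D$ fixed and locally nilpotent.

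The proof is governed by gradings. The threefold $X$ carries an action of $\GG_m^2$ and contains an invariant divisor $Y=\Spec\kk[y_1,y_2]$. A computation of weight spaces produces line bundles whose global sections restrict on $Y$ to exactly $\kk[y_1]$, $\kk[y_2]$ and $\kk[y_1,y_2]$. This uses a line bundle of degree zero and infinite order on an elliptic curve, as do the examples of Rees \cite{Rees} and Zariski \cite{Zariski}. Elementary modifications along $Y$ then express any system of linear equations over $\kk[y_1,y_2]$ in which some unknowns are allowed to involve only one of the variables. Such systems can simulate a counter machine. For this last step we use the encoding of machines by piecewise affine maps of the integers, due to Minsky \cite{Minsky} and Conway \cite{Conway}, and the translation of such maps into functional equations, which Berg and Meinardus carried out for the Collatz map \cite{BM}. By contrast, the polynomials of the form $f(y_1)-g(y_2)$ in a given ideal of $\kk[y_1,y_2]$ can be computed \cite{BKP}.

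Two natural cases are not settled here. We do not know what happens on surfaces. The method also says nothing about triviality of bundles on affine varieties, that is, about freeness of projective modules.

In \S\ref{sec machines} we recall counter machines and translate them into linear equations with separated variables. The geometric construction is made in \S\ref{sec threefold}, where i) is proved. In \S\ref{sec rank two} we reduce the rank to two and prove ii). Parts iii) and iv) are proved in \S\ref{sec appl}, together with a corollary on effective divisors.

\section{Counter machines and separated variables}\label{sec machines}

Throughout, $\NN=\{0,1,2,\dots\}$ and varieties are geometrically integral. A sequence of varieties, bundles or polynomials over $\QQ$ is \emph{computable} if there is an algorithm which, given $n$, writes down equations, transition matrices or coefficients for its $n$th member.

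\subsection{Counter machines}

A \emph{two-counter machine} has two counters with values in $\NN$ and a finite set of states $\{0,1,\dots,s-1\}$. It halts on reaching state $0$. Every other state $i$ has an instruction which refers to one of the two counters and takes one of the following forms:
\begin{enumerate}[label=(\alph*)]
\item increase the counter by one and go to state $i'$;
\item if the counter is positive, decrease it by one and go to state $i'$, and otherwise go to state $i''$.
\end{enumerate}

\begin{thm}[Minsky \cite{Minsky}]\label{minsky}
For every recursively enumerable set $S\subseteq\NN$ there is a two-counter machine which, started in state $1$ with counters $(2^n,0)$, halts if and only if $n\in S$.
\end{thm}

Fix $S$ and such a machine for the rest of the paper. Consider pairs $(m,i)$, where $m\geq1$ is an integer and $i$ is a state. For $i\neq0$, let $\ell$ be $2$ or $3$ according as the instruction of $i$ refers to the first or the second counter, and define the successor of $(m,i)$ to be
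\begin{equation}\label{step}
\begin{cases}
(5\ell m,\ i')&\text{in case (a)},\\
(5m/\ell,\ i')&\text{in case (b), if }\ell\mid m,\\
(5m,\ i'')&\text{in case (b), if }\ell\nmid m.
\end{cases}
\end{equation}
The exponents of $2$ and $3$ in $m$ behave as the two counters, and the exponent of $5$ counts the steps.

The formula $\nu=s(m-1)+i$ gives a bijection between these pairs and $\NN$. It turns \eqref{step} into a map $\tau$ with values in $\NN$, defined on those $\nu$ which are not divisible by $s$. Put
\[ \nu_n=s(2^{2^n}-1)+1. \]
By Theorem \ref{minsky}, the sequence $\nu_n,\tau(\nu_n),\tau^2(\nu_n),\dots$ reaches a multiple of $s$ if and only if $n\in S$.

Let $p=6s$, let $I=\{0,\dots,p-1\}$, and let $I'\subset I$ consist of the elements not divisible by $s$. Note that $0\notin I'$. For $j\in I'$ there are integers $c_j\geq1$ and $d_j\geq0$ such that
\begin{equation}\label{affine}
\tau(pk+j)=c_jk+d_j\qquad\text{for all }k\in\NN.
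\end{equation}
Indeed, adding $p$ to $\nu$ adds $6$ to $m$ and leaves $i$ unchanged. It therefore does not change which line of \eqref{step} applies, and it adds $30\ell s$, $30s/\ell$ or $30s$ respectively to $\tau(\nu)$.

Define a linear operator $T$ on $\kk[y]$ by $Ty^\nu=y^{\tau(\nu)}$ if $s\nmid\nu$, and $Ty^\nu=0$ if $s\mid\nu$.

\begin{lemma}\label{operator}
The operator $1-T$ is injective, and $y^{\nu_n}\in\im(1-T)$ if and only if $n\in S$.
\end{lemma}

\begin{proof}
Grade the vector space $\kk[y]$ by giving $y^\nu$ weight equal to the exponent of $5$ in $m$. Then $T$ raises weights by exactly one. Hence $f$ and $(1-T)f$ have the same component of lowest weight, which proves injectivity.

The monomial $y^{\nu_n}$ has weight zero. So $(1-T)f=y^{\nu_n}$ holds if and only if, for every $k\geq0$, the component of $f$ of weight $k$ is $T^ky^{\nu_n}$. A polynomial with these components exists if and only if $T^ky^{\nu_n}=0$ for large $k$, that is, if and only if $n\in S$.
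\end{proof}

\subsection{Separated systems}

Let $R=\kk[y_1,y_2]$. For $e=(e_1,e_2)\in\{0,1\}^2$ let $R_e\subseteq R$ be the subalgebra generated by the $y_i$ with $e_i=1$. Thus the four algebras $R_e$ are $\kk$, $\kk[y_1]$, $\kk[y_2]$ and $R$.

\begin{definition}\label{def system}
A \emph{separated system} consists of a matrix $\Phi$ over $\QQ[y_1,y_2]$ defining a surjection $R^r\to R^l$, together with types $e(1),\dots,e(r)\in\{0,1\}^2$. We write
\[ \Phi^\circ:R_{e(1)}\oplus\dots\oplus R_{e(r)}\to R^l \]
for the restriction of $\Phi$, which is a $\kk$-linear map.
\end{definition}

\begin{prop}\label{system}
There are a separated system $\Phi$ with $r\geq3$ and a standard basis vector $\varepsilon\in R^l$ such that $\Phi^\circ$ is injective, and such that $y_1^{\nu_n}\varepsilon\in\im\Phi^\circ$ if and only if $n\in S$.
\end{prop}

\begin{proof}
The unknowns and their types are
\[ f_j\in\kk[y_2],\ u_j\in\kk[y_1],\ a_j\in R\quad(j\in I),\qquad v_j\in\kk[y_1],\ b_j\in R\quad(j\in I'). \]
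The components of $\Phi$ are the linear forms
\begin{align}
&u_j-f_j-(y_2-y_1^{p})\,a_j\qquad(j\in I),\label{row1}\\
&v_j-f_j-(y_2-y_1^{c_j})\,b_j\qquad(j\in I'),\label{row2}\\
&\sum_{j\in I}y_1^ju_j-\sum_{j\in I'}y_1^{d_j}v_j,\label{row3}
\end{align}
and $\varepsilon$ is the basis vector corresponding to \eqref{row3}.

We first check that $\Phi$ is surjective when all the unknowns range over $R$. Set all $a_j$ and $b_j$ equal to zero, and set $f_j=0$ for $j\neq0$. The forms \eqref{row1} with $j\neq0$ and the forms \eqref{row2} can be given arbitrary values by choosing $u_j$ and $v_j$. Next, \eqref{row3} can be given an arbitrary value by choosing $u_0$, which has coefficient $1$ in it. Finally \eqref{row1} with $j=0$ can be given an arbitrary value by choosing $f_0$, which occurs in no other form.

Now impose the types. The forms \eqref{row1} and \eqref{row2} vanish exactly when
\[ u_j=f_j(y_1^p),\qquad v_j=f_j(y_1^{c_j}), \]
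and $a_j$, $b_j$ are the corresponding quotients. Their common zeros are thus parametrised by arbitrary polynomials $f_j$ for $j\in I$, or equivalently by the single arbitrary polynomial $f=\sum_{j\in I}y^jf_j(y^p)$. By \eqref{affine}, the value of \eqref{row3} at the zero corresponding to $f$ is $(1-T)f$ evaluated at $y_1$. The proposition now follows from Lemma \ref{operator}.
\end{proof}

\section{Vector bundles on a threefold}\label{sec threefold}

In this section we construct $X$ and realise every separated system by a vector bundle on it.

\subsection{The threefold}

Let $E$ be an elliptic curve over $\QQ$ with origin $o$ and a rational point $q$ of infinite order. Put $M=\cO_E(q)$ and $N=\cO_E(q-o)$. The line bundle $\cO_E(3o)\boxtimes\cO_E(3o)$ on $E\times E$ is very ample. By Bertini's theorem its linear system contains a smooth curve $C$ over $\QQ$ through the point $c=(o,o)$: take a general hyperplane through $c$, which does not contain the tangent plane there. Being an ample divisor on a surface, $C$ is geometrically connected.

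For $e\in\{0,1\}^2$ and $a\in\ZZ^2$ let
\[ L_{e,a}=(M^{e_1}\otimes N^{a_1})\boxtimes(M^{e_2}\otimes N^{a_2}). \]

\begin{lemma}\label{curve}
The space $H^0(C,L_{e,a}|_C)$ is zero if there is an index $i$ with $e_i=0$ and $a_i\neq0$. Otherwise it has dimension one, and if also $a\in\NN^2$ then its generator does not vanish at $c$.
\end{lemma}

\begin{proof}
The bundle $L_{e,a}(-C)$ is an exterior product of two line bundles of negative degree. By the K\"unneth formula it has no cohomology in degrees $0$ and $1$. Restriction to $C$ therefore gives an isomorphism
\[ H^0(E,M^{e_1}\otimes N^{a_1})\otimes H^0(E,M^{e_2}\otimes N^{a_2})\cong H^0(C,L_{e,a}|_C). \]
As $q$ has infinite order, $N^{a_i}$ has a nonzero section only when $a_i=0$, and its sections are then the constants. The bundle $M\otimes N^{a_i}$ has degree one. Up to a scalar it has a unique nonzero section, whose only zero is the point $(a_i+1)q$ of the group $E$. For $a_i\geq0$ this point is not $o$.
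\end{proof}

Let $N_1$ and $N_2$ be the pullbacks of $N$ under the two projections $C\to E$, and define
\[ \pi:X=\Spec_C\Sym(N_1\oplus N_2)\longrightarrow C. \]
This is a smooth quasi-projective threefold, on which $\GG_m^2$ acts by scaling the fibres. Let $Y=\pi^{-1}(c)$, and for $e\in\{0,1\}^2$ let $\cM_e=\pi^*(L_{e,0}|_C)$. Choose an affine neighbourhood $C_0$ of $c$ and trivialisations over $C_0$ of $N_1$, $N_2$ and the $L_{e,0}|_C$. They give fibre coordinates $y_1,y_2$ on $X_0=\pi^{-1}(C_0)$, and identifications $Y=\Spec R$ and $\cM_e|_Y=\cO_Y$.

\begin{prop}\label{restrict}
The restriction map $H^0(X,\cM_e)\to H^0(Y,\cO_Y)=R$ is injective with image $R_e$. In particular $H^0(X,\cO_X)=\kk$.
\end{prop}

\begin{proof}
The weight decomposition for $\GG_m^2$ is
\[ H^0(X,\cM_e)=\bigoplus_{a\in\NN^2}H^0(C,L_{e,a}|_C). \]
Restriction to $Y$ maps the summand of weight $a$ to the line $\kk\,y_1^{a_1}y_2^{a_2}$ by evaluation at $c$. By Lemma \ref{curve}, the summand maps isomorphically onto this line if the monomial lies in $R_e$, and the summand is zero otherwise.
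\end{proof}

\subsection{From separated systems to vector bundles}

Let $\Phi$ be a separated system, and put $\cA=\cM_{e(1)}\oplus\dots\oplus\cM_{e(r)}$. Restriction to $Y$ followed by $\Phi$ is a surjective map of sheaves $\phi:\cA\to\cO_Y^{\oplus l}$. For $g\in R^l$ define
\[ \cF=\ker\phi,\qquad \cE(g)=\ker\big((\phi,-g):\cA\oplus\cO_X\to\cO_Y^{\oplus l}\big). \]
Since $Y$ is a Cartier divisor, $\cO_Y^{\oplus l}$ has projective dimension at most one at every point of $X$. Hence $\cF$ and $\cE(g)$ are locally free, of ranks $r$ and $r+1$. As $\phi$ is surjective, projection to the summand $\cO_X$ gives an exact sequence
\begin{equation}\label{ext}
0\to\cF\to\cE(g)\to\cO_X\to0.
\end{equation}
Taking global sections is left exact, so Proposition \ref{restrict} gives
\begin{equation}\label{sections}
H^0(X,\cE(g))=\Big\{(u,\lambda)\in\bigoplus_jR_{e(j)}\oplus\kk\ :\ \Phi^\circ u=\lambda g\Big\}.
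\end{equation}
In particular \eqref{ext} splits if and only if $g\in\im\Phi^\circ$.

\begin{proof}[Proof of Theorem \ref{main} i)]
Take the system of Proposition \ref{system}, and let $\cE_n=\cE(y_1^{\nu_n}\varepsilon)$. If $n\in S$ then \eqref{ext} splits. If it splits then $\cE_n\cong\cF\oplus\cO_X$, and any bundle isomorphic to $\cF\oplus\cO_X$ has a nonzero section. Finally, suppose that $(u,\lambda)$ is a nonzero element of \eqref{sections}. Then $\lambda\neq0$ because $\Phi^\circ$ is injective. So $y_1^{\nu_n}\varepsilon\in\im\Phi^\circ$, and $n\in S$. The four conditions are therefore equivalent.

To see that the sequence is computable, we write down its extension classes. Let $X_1=X\setminus Y$. As $X_0$ is affine, we can fix $\sigma\in H^0(X_0,\cA)$ with $\phi(\sigma)=\varepsilon$. The section $1$ of $\cO_X$ lifts to $(y_1^{\nu_n}\sigma,1)$ over $X_0$ and to $(0,1)$ over $X_1$. Since $\cF=\cA$ over $X_1$, the extension class $\xi_n\in H^1(X,\cF)$ is represented by the cocycle
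\begin{equation}\label{cocycle}
y_1^{\nu_n}\sigma\in H^0(X_0\cap X_1,\cF),
\end{equation}
in which only the exponent depends on $n$.
\end{proof}

\section{Reduction to rank two}\label{sec rank two}

We now turn $\xi_n$ into a cohomology class of a structure sheaf. The first step replaces a vector bundle by a line bundle at the cost of one dimension.

\begin{lemma}\label{line}
Let $\mathcal{G}$ be a vector bundle of rank $r\geq3$ on $X$, defined over $\QQ$. There are a smooth quasi-projective fourfold $X'$, a projective morphism $\rho:X'\to X$ and a line bundle $L$ on $X'$, all defined over $\QQ$, such that $\rho_*\cO_{X'}=\cO_X$ and $\rho_*L=\mathcal{G}$.
\end{lemma}

\begin{proof}
Let $\rho:P=\Proj\Sym\mathcal{G}\to X$, so that $\rho_*\cO_P(1)=\mathcal{G}$. Embed $P$ in a projective space by a line bundle $H$ which has degree $d\geq2$ on the fibres of $\rho$. By Bertini's theorem, the intersection $X'$ of $P$ with $r-2$ general hyperplanes is smooth of pure dimension $4$. Put $L=\cO_P(1)|_{X'}$.

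The ideal sheaf $\mathcal{I}$ of $X'$ has a Koszul resolution
\[ 0\to K_{r-2}\to\dots\to K_1\to\mathcal{I}\to0, \]
where $K_i$ is a sum of copies of $H^{-i}$. Let $t\in\{0,1\}$. On the fibres $\PP^{r-1}$ the summands of $K_i(t)$ have degree $t-di<0$, so $R^j\rho_*K_i(t)=0$ for $j\leq r-2$. In particular $R^{j+i-1}\rho_*K_i(t)=0$ whenever $j\in\{0,1\}$ and $1\leq i\leq r-2$. It follows that $\rho_*\mathcal{I}(t)$ and $R^1\rho_*\mathcal{I}(t)$ vanish, and hence that $\rho_*\cO_P(t)\cong\rho_*L^t$. The case $t=0$ also shows that $X'$ is geometrically connected.
\end{proof}

The second step uses a grading by $\GG_m$ whose part of weight zero consists of the constants.

\begin{proof}[Proof of Theorem \ref{main} ii)]
Apply Lemma \ref{line} to $\cF$, and let
\[ Z=\Spec_{X'}\bigoplus_{t\geq0}L^t. \]
This is a smooth quasi-projective fivefold, and
\[ H^i(Z,\cO_Z)=\bigoplus_{t\geq0}H^i(X',L^t). \]
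The part of $H^0(Z,\cO_Z)$ of weight zero is $H^0(X,\cO_X)=\kk$. The Leray spectral sequence gives an injection
\[ H^1(X,\cF)=H^1(X,\rho_*L)\hookrightarrow H^1(X',L)\subseteq H^1(Z,\cO_Z). \]
Let $\eta_n$ be the image of $\xi_n$. It has weight one, and by i) it vanishes if and only if $n\in S$.

Let $Z_0$ and $Z_1$ be the preimages of $X_0$ and $X_1$. Over $X_0\cap X_1$ the section $\sigma$ of $\cF=\rho_*L$ defines a function $h$ of weight one on $Z_0\cap Z_1$. Let $y$ be the pullback of $y_1$. By \eqref{cocycle}, the class $\eta_n$ is represented by $hy^{\nu_n}$. Thus the bundle $\cV_n$ in the statement is an extension
\[ 0\to\cO_Z\to\cV_n\to\cO_Z\to0 \]
whose class is $\eta_n$, up to the choice of sign convention. If $n\in S$ the extension splits and $\cV_n$ is trivial.

Conversely, suppose that $\cV_n$ is globally generated. Then some section of $\cV_n$ maps to a function $f\in H^0(Z,\cO_Z)$ whose restriction to the zero section $X'\subset Z$ is not zero. This restriction is the component $f_0\in\kk$ of weight zero. Since $f$ lifts to $\cV_n$, we have $f\eta_n=0$. The component of $f\eta_n$ of weight one is $f_0\eta_n$. Hence $\eta_n=0$ and $n\in S$.
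\end{proof}

\begin{rmk}
The classes $\eta_n$ also classify principal $\GG_a$-bundles on $Z$. So triviality of principal $\GG_a$-bundles on this fivefold is undecidable as well.
\end{rmk}

\section{Applications}\label{sec appl}

\subsection{Effective divisors}

\begin{corollary}\label{effective}
No algorithm decides, given a smooth quasi-projective fourfold over $\QQ$ and a divisor on it, whether the divisor is linearly equivalent to an effective divisor.
\end{corollary}

\begin{proof}
Lemma \ref{line} applied to $\cE_n$ gives a fourfold and a line bundle on it whose space of sections is $H^0(X,\cE_n)$. The construction is computable. Indeed, one can search for generating sections of a twist of $\cE_n$, which embed its projectivisation in the product of $X$ with a projective space. One then enumerates tuples of rational hyperplanes until the intersection is smooth of the expected dimension, a condition which can be tested by the Jacobian criterion. Now apply Theorem \ref{main} i) to a set $S$ which is not recursive.
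\end{proof}

\subsection{Actions of the additive group}

A section of $\cE_n$ defines an action of $\GG_a$ on the total space of $\cE_n$ by translations. We compactify the fibres and blow up a subvariety at infinity so as to exclude all other actions. In proving that no action exists we may assume that $\kk$ is algebraically closed.

\begin{lemma}\label{rigid}
Every action of $\GG_a$ on $X$ is trivial.
\end{lemma}

\begin{proof}
The curve $C$ lies in an abelian surface, so $\pi$ is constant on the orbits. The vector field generating the action is therefore a section of $T_{X/C}=\pi^*(N_1^{-1}\oplus N_2^{-1})$. By the case $e=0$ of Lemma \ref{curve}, the only such sections are the fields $\lambda_1y_1\partial_{y_1}+\lambda_2y_2\partial_{y_2}$ with $\lambda_i\in\kk$. Such a field is locally nilpotent on $Y$ only if it is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} iii)]
Let $P\to X$ be the bundle of lines in $\cE_n\oplus\cO_X$, and let $P_\infty\subset P$ be the bundle of lines in $\cE_n$, whose fibres are $\PP^r$. Embed $P_\infty$ by a line bundle of degree at least two on the fibres. Let $\Sigma$ be an intersection of $P_\infty$ with $r$ hyperplanes which is smooth of pure dimension $3$; it can be found by a search, as in Corollary \ref{effective}. The geometric generic fibre of $\Sigma\to X$ is a finite reduced complete intersection of hypersurfaces of degree at least two in $\PP^r$. Its homogeneous ideal contains no linear form, so it spans $\PP^r$.

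Let $W_n$ be the blow-up of $P$ along $\Sigma$. It is smooth and quasi-projective of dimension $r+4$.

If $n\in S$ then $\cE_n$ has a nonzero section $w$. The action $t\cdot(v,\lambda)=(v+t\lambda w,\lambda)$ of $\GG_a$ on $\cE_n\oplus\cO_X$ induces a non-trivial action on $P$. This fixes $P_\infty$ pointwise, and so it lifts to $W_n$.

Conversely, suppose that $\GG_a$ acts non-trivially on $W_n$. We use Blanchard's lemma \cite[Proposition 4.2.1]{BSU}: if $f:V\to V'$ is proper with $f_*\cO_V=\cO_{V'}$, then an action of a connected algebraic group on $V$ descends uniquely to $V'$. The action thus descends to $P$, where it is non-trivial and preserves $\Sigma$. It descends further to $X$, where it is trivial by Lemma \ref{rigid}.

The action on $P$ is therefore generated by a nonzero traceless endomorphism $\theta$ of $\cE_n\oplus\cO_X$, and $\theta$ is nilpotent because $\GG_a$ is unipotent. As $\GG_a$ is connected, it fixes each point of the geometric generic fibre of $\Sigma$. These points are then eigenlines of a nilpotent endomorphism, so $\theta$ kills them. They span the fibre of $\cE_n$, and hence $\theta$ kills $\cE_n$. Since $\theta$ is traceless and nonzero, $\theta(0,1)$ is a nonzero section of $\cE_n$. By i), $n\in S$.
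\end{proof}

\subsection{The image of a triangular derivation}

To prove iv) we repeat the construction of \S\ref{sec threefold} equivariantly on an affine space. The role of the elliptic curve is taken by Roberts' derivation
\[ D_0=x_1^3\partial_{s_1}+x_2^3\partial_{s_2}+x_3^3\partial_{s_3}+(x_1x_2x_3)^2\partial_y \]
of $B_0=\kk[x_1,x_2,x_3,s_1,s_2,s_3,y]$. We need the following result of Roberts \cite{Roberts} (see also \cite[Chapter 7]{Fr}):
\begin{equation}\label{roberts}
\text{for each }k\geq0,\ \ker D_0\text{ contains an element }x_1y^k+(\text{terms of lower degree in }y).
\end{equation}
Give $x_1,x_2,x_3$ the weights $1,-1,0$, give $s_1,s_2,s_3$ the weights $3,-3,0$, and give $y$ weight $0$. Then $D_0$ preserves weights. Let $J_0=(x_2,x_3,s_2,s_3)$.

\begin{lemma}\label{gadget}
The image in $B_0/J_0=\kk[x_1,s_1,y]$ of the part of $\ker D_0$ of weight $0$ is $\kk$, and the image of the part of weight $1$ is $x_1\kk[y]$.
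\end{lemma}

\begin{proof}
The parts of $B_0/J_0$ of weights $0$ and $1$ are $\kk[y]$ and $x_1\kk[y]$. Suppose that $y^k$, with $k\geq1$, has coefficient $\lambda$ in a polynomial $f$. Then $(x_1x_2x_3)^2y^{k-1}$ has coefficient $k\lambda$ in $D_0f$, because this monomial is not divisible by any $x_i^3$. So $\lambda=0$ if $D_0f=0$, which proves the first assertion. The second follows by taking the components of weight one of the elements in \eqref{roberts}.
\end{proof}

Let $B=B_0\otimes B_0$, with its grading by $\ZZ^2$, and let $D_1$ and $D_2$ be the derivations given by $D_0$ on the two factors. Write $y_1,y_2$ for the two copies of $y$, so that $R\subset B$. For $e\in\{0,1\}^2$ write $\mathbf{x}^e=x_1^{e_1}\otimes x_1^{e_2}$. Let $J\subset B$ be the ideal generated by the two copies of $J_0$. Since $\ker D_1\cap\ker D_2=\ker D_0\otimes\ker D_0$, Lemma \ref{gadget} gives an analogue of Proposition \ref{restrict}:
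\begin{equation}\label{image}
\text{the part of }\ker D_1\cap\ker D_2\text{ of weight }e\text{ has image }\mathbf{x}^eR_e\text{ in }B/J.
\end{equation}

We make $J$ principal by passing to the extended Rees algebra
\[ \widetilde B=B[t,\,t^{-1}J]\subset B[t,t^{-1}]. \]
This is a polynomial ring. Its variables are $t$, the eight variables generating $J$ divided by $t$, and the other six variables of $B$. It is graded by $\ZZ^2$, with $t$ of weight zero, and also by the exponent of $t$ in $B[t,t^{-1}]$. For the latter grading, the parts of degree zero of $\widetilde B$ and of $t\widetilde B$ are $B$ and $J$.

Extend $D_1$ and $D_2$ by $D_\kappa t=0$. They preserve both gradings. They also preserve $\widetilde B$, because in either factor
\[ D_0(s_i/t)=t^2(x_i/t)^3\quad(i=2,3),\qquad D_0y=t^4x_1^2(x_2/t)^2(x_3/t)^2. \]

Take the system $\Phi$ of Proposition \ref{system} and let $g=y_1^{\nu_n}\varepsilon$. Define a matrix $\Psi$ and a vector $G$ by
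\[ \Psi_{ij}=\mathbf{x}^{(1,1)-e(j)}\Phi_{ij},\qquad G_i=\mathbf{x}^{(1,1)}g_i. \]
Their entries are polynomials in the copies of $x_1$ and $y$. Hence $D_\kappa\Psi_{ij}$ and $D_\kappa G_i$ lie in $t\widetilde B$ for $\kappa=1,2$.

\begin{lemma}\label{lift}
We have $n\in S$ if and only if there are $u\in\widetilde B^r$ and $v\in\widetilde B^l$ such that
\begin{equation}\label{pde}
D_1u=D_2u=0,\qquad\Psi u-tv=G.
\end{equation}
\end{lemma}

\begin{proof}
If $n\in S$, choose $f$ with $\Phi^\circ f=g$. By \eqref{image} we can lift each $\mathbf{x}^{e(j)}f_j$ to an element $u_j\in B$ killed by $D_1$ and $D_2$. The entries of $\Psi u-G$ then lie in $J\subset t\widetilde B$, and this determines $v$.

Conversely, given a solution of \eqref{pde}, let $u_j'\in B$ be the component of $u_j$ of weight $e(j)$ and of degree zero in $t$. It is killed by $D_1$ and $D_2$. Taking the component of weight $(1,1)$ and degree zero of the last equation gives $\Psi u'\equiv G$ modulo $J$. By \eqref{image} we have $u_j'\equiv\mathbf{x}^{e(j)}f_j$ for some $f_j\in R_{e(j)}$. Cancelling $\mathbf{x}^{(1,1)}$ in the domain $B/J$ gives $\Phi^\circ f=g$, so $n\in S$.
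\end{proof}

\begin{proof}[Proof of Theorem \ref{main} iv)]
It remains to combine \eqref{pde} into one equation. Adjoin to $\widetilde B$ variables $\alpha_j$ for $1\leq j\leq r$, variables $\beta_i,\gamma_i$ for $1\leq i\leq l$, and variables $z_1,z_2,z_3$. Extend $D_1$ and $D_2$, and define a $\widetilde B$-linear derivation $D_3$, by
\[ D_\kappa\alpha_j=-\sum_i\frac{D_\kappa\Psi_{ij}}{t}\,\beta_i\quad(\kappa=1,2),\qquad D_3\alpha_j=\sum_i\Psi_{ij}\gamma_i,\qquad D_3\beta_i=-t\gamma_i, \]
all other values on the new variables being zero. Put
\[ D=z_1D_1+z_2D_2+z_3D_3,\qquad \Gamma_n=z_3\sum_iG_i\gamma_i-\sum_{\kappa=1}^2z_\kappa\sum_i\frac{D_\kappa G_i}{t}\,\beta_i. \]
The derivation $D$ does not depend on $n$. It is triangular if we list first $z_1,z_2,z_3,t$, then the variables coming from the $x_i$, then those coming from the $s_i$, then $y_1,y_2$, and finally the $\gamma_i$, the $\beta_i$ and the $\alpha_j$ in this order.

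For $w=\sum_ju_j\alpha_j+\sum_iv_i\beta_i$ with coefficients in $\widetilde B$ we have
\begin{align*}
D_\kappa w&=\sum_j(D_\kappa u_j)\,\alpha_j+\sum_i\Big(D_\kappa v-\frac{(D_\kappa\Psi)u}{t}\Big)_i\,\beta_i\qquad(\kappa=1,2),\\
D_3w&=\sum_i(\Psi u-tv)_i\,\gamma_i.
\end{align*}
If $(u,v)$ solves \eqref{pde}, then applying $D_\kappa$ to $\Psi u-tv=G$ shows that the coefficient of $\beta_i$ in $D_\kappa w$ is $-(D_\kappa G_i)/t$. Hence $Dw=\Gamma_n$.

Conversely, suppose that $Dw=\Gamma_n$ for some polynomial $w$. The derivation $D$ raises the total degree in the $z_\kappa$ by one, and it preserves the total degree in the $\alpha_j,\beta_i,\gamma_i$. Passing to a homogeneous component, we may assume that
\[ w=\sum_ju_j\alpha_j+\sum_iv_i\beta_i+\sum_iv_i'\gamma_i \]
with coefficients in $\widetilde B$. The last sum contributes to $Dw$ only multiples of $z_1\gamma_i$ and $z_2\gamma_i$. Comparing the coefficients of $z_1\alpha_j$, $z_2\alpha_j$ and $z_3\gamma_i$ in $Dw=\Gamma_n$ therefore gives \eqref{pde}. The result follows from Lemma \ref{lift}.
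\end{proof}

\begin{rmk}
Since $D$ is locally nilpotent, the operator $\sum_{k\geq0}D^k/(k+1)!$ is invertible, and so $\exp(D)-1$ has the same image as $D$. Thus for the fixed triangular automorphism $\exp(D)$ it is also undecidable whether a given polynomial has the form $\exp(D)w-w$.
\end{rmk}

\end{document}
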